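\documentclass[aps,prl,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\E}{\mathcal{E}}
\begin{document}
\title{Order of the superconducting transition in the three-dimensional
attractive Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the attractive Hubbard model on the cubic lattice has no
ordinary first-order transition, for any attraction, chemical potential and
nonzero temperature. The superconducting order parameter can jump only where
infinitely many pure phases coexist, with amplitudes dense in an interval. The
density, double occupancy or kinetic energy can jump only if each intermediate
value is carried by a superconducting pure phase. Unless such an infinite
degeneracy unrelated to symmetry occurs, which we do not exclude, the order
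parameter therefore vanishes continuously at $T_c$ and there is no latent
heat, throughout the BCS-BEC crossover. In the normal state a first-order
pairing transition is excluded without any assumption. The proof needs neither
a small parameter nor an infrared bound.
\end{abstract}

\maketitle

The attractive Hubbard model (AHM) is the simplest lattice Hamiltonian that
interpolates between BCS pairing and Bose-Einstein condensation (BEC) of
tightly bound pairs \cite{micnas}. Sewer, Zotos and Beck charted its
three-dimensional (3D) phase diagram by quantum Monte Carlo \cite{szb}, and
its superfluid phase has now been reported in an optical lattice \cite{zhu}.
Their analysis raises two questions about the order of transitions. First, the
extrapolation of $T_c$ treats the superconducting transition as continuous.
Second, the splitting of the pairing scale $T^*$ from $T_c$ near $U=4.3t$ at
quarter filling was read as the trace of a first-order transition, found in
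the metastable normal solution of dynamical mean-field theory (DMFT)
\cite{keller,capone}. Simulations cannot rule out a weak discontinuity, and
self-consistent ladder theory actually produces one for the continuum gas
\cite{haussmann}. An order parameter may also jump by a mechanism unrelated to
latent heat, as in the $1/r^2$ Ising chain \cite{thouless}. The proof of
continuity for the 3D Ising model \cite{ads} uses an infrared bound, which is
not available for the AHM.

Rigorous knowledge of the model has grown recently. At strong coupling, Grover
proved a spin gap \cite{grover}, and Mishra and Senthilkumar proved pair order
at half filling, in the 3D ground state and at low temperature in four or more
dimensions \cite{ms}. Rayudu {\it et al.}\ proved a Lee-Yang theorem in the
pairing field \cite{rmzt}. These results leave the behavior at $T_c$ open.

In this Letter we prove two statements. They hold at every point
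$p_0=(U,\mu,T)$ with $U,T>0$, the terms being defined below.

(A) {\it If the order parameter $M$ is discontinuous at $p_0$, the amplitudes
of the pure phases coexisting at $p_0$ are dense in an interval.}

(B) {\it If the density, the double occupancy or the kinetic energy has two
equilibrium values at $p_0$, every value strictly between them is taken by a
superconducting pure phase.}

Hence all four quantities are continuous wherever finitely many phases coexist
up to symmetry. The main work is the proof of (A).

{\it Model and method.} ---
On a periodic cubic lattice of even side $L$, with $t>0$ fixed, let
\begin{equation}
H=-t\!\sum_{\langle xy\rangle,\sigma}\!(c^\dagger_{x\sigma}c_{y\sigma}
+\mbox{H.c.})-\sum_x(Un_{x\uparrow}n_{x\downarrow}+\mu n_x).
\end{equation}
Put $\Delta_x=c_{x\downarrow}c_{x\uparrow}$ and
$H_m=H-m\sum_x(\Delta_x+\Delta_x^\dagger)$. The pressure
$P(p,m)=\lim TL^{-3}\ln\Tr e^{-\beta H_m}$ is continuous, and convex in $m$.
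The order parameter
\begin{equation}
M(p)=\inf_{m>0}\frac{P(p,m)-P(p,0)}{2m}
\end{equation}
is thus upper semicontinuous.

We use the following standard facts \cite{general}. The translation-invariant
equilibrium states form a compact convex set. It contains the limits of Gibbs
states with converging parameters. Each member is a mixture of ergodic
members, the {\it pure phases}, in which spatial averages do not fluctuate.
The right derivative of $P$ along a perturbation is the largest equilibrium
value of the conjugate observable. In particular $M$ is the largest value of
$|\langle\Delta_x\rangle|$ in a pure phase. We call
$|\langle\Delta_x\rangle|$ the {\it amplitude} of the phase. At half filling,
$\mu=-U/2$, a pseudospin symmetry rotates pair order into charge order
\cite{yz}. There (A) refers to phases ergodic under even translations, and
amplitude means the invariant length
$[|\overline{\Delta}|^2+(n_A-n_B)^2/16]^{1/2}$, where $\overline\Delta$ is
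the mean of $\langle\Delta_x\rangle$ over the sublattices $A,B$.

Our tool is a Lee-Yang theorem with independent sources for $\Delta$ and
$\Delta^\dagger$. Versions of it appear in Ref.~\cite{rmzt} and in Lemma 2.3
of Ref.~\cite{ms}, and we derive the form needed here. For a real unit orbital
$o$ let $\Delta_o=c_{o\downarrow}c_{o\uparrow}$. Subtract from $H$ the
possibly time-dependent term $\sum_o(a_o\Delta_o^\dagger+b_o\Delta_o)$, which
includes the field $m>0$. The sources are {\it admissible} if
$\mathsf a=\sum a_ooo^T$ and $\mathsf b=\sum b_ooo^T$ have positive definite
real parts. Let $Z[W]$ be the partition function with a time-ordered product
$W$ of pair operators inserted. Coinciding times are treated as limits.

(i) {\it For admissible sources $Z\ne0$.} At $U=0$ a Trotter product of step
$\tau_0$ gives
\begin{equation}
Z=\det\begin{pmatrix}\tau_0\mathsf a&-\mathsf D\\
\mathsf D^T&\tau_0\mathsf b\end{pmatrix},
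\label{det}
\end{equation}
with $\mathsf D$ the real space-time matrix of one spin species. The Hermitian
part is positive definite, so $Z\ne0$. The attraction is restored by applying
$1+(U/\tau_0)\partial_a\partial_b$ at each space-time point. This preserves
the absence of zeros \cite{ls}. Indeed $Z$ is affine in $a$ and in $b$, so
$Z_{ab}/Z=(Z_a/Z)(Z_{ab}/Z_a)$ is either zero or a product of two numbers
with positive real part, and is never negative. Hurwitz's theorem lets
$\tau_0\to0$. Instantaneous sources $e^{\alpha\Delta}=1+\alpha\Delta$ with
$\re\alpha>0$ are allowed. Hence $Z[W]$ vanishes nowhere or identically, and
in the first case $\re(Z[W\Delta]/Z[W])\ge0$. The same holds for
$\Delta^\dagger$.

(ii) {\it For nonnegative sources $Z[W]\ge0$.} Decouple the attraction by a
Gaussian white noise $\phi_x(\tau)$ of variance $U$, coupled to $n_x$. For
each $\phi$, the coefficients of (\ref{det}) in the sources are determinants
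of real antisymmetric matrices, hence squares. In particular $\phi$ has a
positive weight.

(iii) {\it If all $\arg a_o$ and $-\arg b_o$ lie in an interval shorter than
$\pi$, so does $\arg\langle\Delta\rangle$.} To see this, apply
$\re\langle\Delta\rangle\ge0$ after every gauge rotation that makes the
sources admissible. Differentiating at nonnegative sources gives the Rayleigh
inequalities \cite{bbl} for connected correlations,
\begin{equation}
\langle\Delta_1;\Delta_2^\dagger\rangle\ge0,\quad
\langle\Delta_1;\Delta_2\rangle\le0,\quad
\langle\Delta_1^\dagger;\Delta_2^\dagger\rangle\le0 .
\label{ray}
\end{equation}

(iv) {\it Let admissible sources depend analytically on $z$ in a disc, and be
static, nonnegative and Hermitian at its center. Within $2/3$ of the radius,
$|\langle W\rangle|\le5^k$ if $W$ has $k$ factors.} At the center
$|\langle W\rangle|\le1$ by H\"older's inequality. Elsewhere apply Harnack's
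inequality to the $k$ successive ratios in (i). Where the sources are
nonnegative, the bound extends to any even fermion monomial of degree $k$. The
reason is Schwarz's inequality between the spin species \cite{lieb}, applied
to the expansion in (ii). It bounds the squared expectation by
$\langle W_\uparrow\rangle\langle W_\downarrow\rangle$, where $W_\sigma$ is
the spin-$\sigma$ part of the monomial with each $c$ replaced by $\Delta$.

{\it Local twists.} ---
Suppose $M$ is discontinuous at $p_0$. Then $M_0=M(p_0)>0$, and for every
small $d>0$ there are $p_j\to p_0$ with $M(p_j)<(1-d)M_0$. At fixed $m>0$,
convexity gives $\liminf\langle\Delta_x\rangle\ge M_0$ as $L,j\to\infty$. At
fixed $j$ and small enough $m$, it gives $\langle\Delta_x\rangle<(1-d)M_0$ for
all large $L$. We can therefore tune $m$ so that
\begin{equation}
\langle\Delta_x\rangle=(1-d)M_0 .
\label{bg}
\end{equation}
This $m$ stays away from zero as $L\to\infty$, and tends to zero as
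$j\to\infty$. We call these Gibbs states {\it backgrounds}, and always take
$j$ large and then $L$ large. The aim is to show that the phase of the pair
field is pinned in the backgrounds, so that the deficit $d$ cannot be due to
phase fluctuations.

Let $\Phi_x$ be the average of $\Delta_y/M_0$ over the block $x+[0,\ell)^3$.
For a field $h_x\ge0$ of mass $|h|=\sum h_x$, and a real twist $|v_x|\le1$,
consider
\begin{equation}
Z(z)=\Tr e^{-\beta H_m+\sum_xh_x(e^{zv_x}\Phi_x^\dagger+e^{-zv_x}\Phi_x)} .
\end{equation}
The sources are admissible for $|\im z|<\pi/2$, Hermitian for imaginary $z$,
and nonnegative for real $z$. Put $r_x(z)=\langle\Phi_x\rangle$. Since $H_m$
is real, $\langle\Phi_x^\dagger\rangle=r_x(-z)$ and $Z(z)$ is even. As
$|\arg r_x|\le\pi/2$, we have for $|z|\le1$
\begin{align}
\ln r_x(z)&=\ln\rho_x+zu_x+z^2w_x+\dots,\label{r}\\
\ln Z(z)&=\ln Z(0)+z^2\E_h(v)+O(|h|z^4).\label{Z}
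\end{align}
The coefficients are real, and $u_x$, $w_x$ and the Taylor remainders have
bounds depending only on $M_0$. By (iii), $u_x=\sum_y\pi_{xy}v_y$ with
$\pi_{xy}\ge0$ and $\sum_y\pi_{xy}\le1$. The matrix
$C_{xy}=h_x\rho_x\pi_{xy}$ is $h_xh_y$ times a susceptibility, so it is
symmetric. Therefore
\begin{align}
\E_h(v)&=\sum_xh_x\rho_xv_x(v_x-u_x)\nonumber\\
&=\tfrac12\sum_{x,y}C_{xy}(v_x-v_y)^2+\sum_x\kappa_xv_x^2,
\quad\kappa_x\ge0 .
\label{form}
\end{align}
This quadratic form measures the cost of the twist. For all real $v$ it obeys
$\E_h(\sin v)\le\E_h(v)\le2\sum h_x\rho_xv_x^2$. We write $[\,\cdot\,]_B$ for
the average over a cube $B$.

{\it Bound on the local amplitude.} ---
We first show that there are $\ell\ge1/d$ and $s>0$ such that, for real or
imaginary $z$ with $|z|\le1$,
\begin{equation}
[\,r(z)\,r(-z)\,]_B\le1+d ,
\label{amp}
\end{equation}
provided $B$ has side at least $1/s$, $\max h\le s$ and $|h|\le s|B|$.

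We have $r_x(z)r_x(-z)\le\langle\Phi_x^\dagger\Phi_x\rangle$, by Schwarz's
inequality for imaginary $z$ and by (\ref{ray}) for real $z$. In each
equilibrium state at $p_0$, $\langle\Phi^\dagger\Phi\rangle$ decreases under
doubling of $\ell$, to a limit at most 1. By compactness we can fix
$\ell\ge1/d$ so that it is below $1+d/8$ in all of them. For small
$\lambda>0$, and then large $B$ and $j$, it follows that
\begin{equation}
\ln\frac{\Tr e^{-\beta H_m+\lambda\sum_{x\in B}\Phi_x^\dagger\Phi_x}}
{\Tr e^{-\beta H_m}}\le\lambda(1+d/2)|B| ,
\label{press}
\end{equation}
because cutting out $B$ and replacing $(p_j,m)$ by $(p_0,0)$ inside it costs
$o(|B|)$. For imaginary $z$, the Peierls-Bogoliubov inequality turns
(\ref{press}) into (\ref{amp}), the sources contributing $O(|h|)$.

For real $z$ the exponent is not Hermitian. We use instead Jensen's inequality
for the positive weight of $\phi$. Tile $B$ with cells $c$ of a fixed side
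much larger than $\ell$. Let $O_c$ be the sum of $\Phi_x^\dagger\Phi_x$ over
the blocks in $c$ at distance more than 3 from its boundary. By (iv), the
omitted blocks contribute less than $d/10$ to (\ref{amp}) when the cells are
large.

By an insertion we mean a sum or integral of time-ordered products of even
monomials. Its {\it size} is the total absolute value of its coefficients,
each weighted by $5^{\rm degree}$. The size bounds its expectation, by (iv).
It also bounds the factor by which the insertion can enlarge a Hermitian
trace, by H\"older's inequality. We claim that for any $\delta>0$ there is a
bounded real function $F_c$ of the noise in $c$ whose effect, for small $s$,
is to insert $\beta^{-1}\int O_c(\tau)d\tau$ up to an error of size $\delta$.

To construct it, let $E_{xy}=\sum_\sigma c^\dagger_{x\sigma}c_{y\sigma}$. For
neighbors, $[n_x,[H,n_y]]=-t(E_{xy}+E_{yx})$, and another commutator with
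$n_x$ gives $E_{xy}-E_{yx}$. Commutators of these give all $E_{xy}$. Moreover
$2\Delta_x^\dagger\Delta_y=E_{xy}^2$ for $x\ne y$, and
$2\Delta_x^\dagger\Delta_x=n_x(n_x-1)$. Thus $O_c$ is a real polynomial in
the operators $n_x$ and $[H,n_x]$. We treat each of its products in four
steps.

First, smear the factors, in their order, with smooth bumps on disjoint
consecutive time intervals of length $\eta$. Time derivatives insert local
commutators, so the error has size $O(\eta)$. Second, replace $[H,n_x]$ by
$\partial_\tau n_x$, with error $O(s+m)$, and integrate by parts. Each factor
is now of the form $\int fn_x\,d\tau$. Third, the product of these factors is
inserted exactly by the product of the variables
$\xi=U^{-1}\int f\phi_x\,d\tau$. This is Gaussian integration by parts, the
supports being disjoint. Fourth, replace $\xi$ by the bounded function
$q^{-1}\sin q\xi$. Since $e^{iq\xi}$ inserts a constant $1+O(q^2)$ times the
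time-ordered exponential of $iq\int fn_x$, the error vanishes as $q\to0$. The
claim follows. It remains valid in the presence of insertions in other cells,
which commute with all the operators involved.

For small $\lambda$, the factor $1+\lambda F_c$ thus adds $\lambda O_c$ to the
exponent, up to an insertion of size $2\lambda\delta$. Expand the product over
cells in these errors and in the sources $h$, and use H\"older's inequality,
$O_c\ge0$ and (\ref{press}). Also $Z(z)\ge\Tr e^{-\beta H_m}$ by (ii). With
Jensen's inequality on the left, we obtain
\begin{align}
\sum_c\big(\lambda\langle O_c\rangle-\lambda\delta-C\lambda^2\big)
&\le\ln\Big\langle\prod_c(1+\lambda F_c)\Big\rangle\nonumber\\
&\le\lambda\big(1+\tfrac d2+2\delta\big)|B|+C|h| .
\end{align}
Taking $\delta=d/20$, then $\lambda$ small, then $s$ small, proves
(\ref{amp}).

{\it Phase stiffness.} ---
A {\it cube field} is $h=N1_B/|B|$. It is {\it weak} if $B$ is large and
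$N/|B|$ is small, with thresholds that depend on $d$ and the other constants
but not on $j$ or $L$. Given $\Lambda$, a cube field $h'$ on $B'$ is
{\it comparable} to $h$ if $|h'|\le\Lambda N$, $|B'|\ge|B|$, and $B'$ lies in
the concentric cube $\Lambda B$. We proceed in three steps.

{\it Step 1. Fix $\Lambda$ and $\varepsilon$, and let $d$ be small enough.
For each weak cube field $h$ and each $|v|\le1$ there is $|u|\le1$ such that,
for all comparable $h'$ and unit lattice vectors $e$,}
\begin{gather}
N[(v-u)^2]_B+\E_{h'}(u)\le\E_h(v)+\varepsilon N,\label{transfer}\\
[(u_{x+e}-u_x)^2]_{B'}\le\varepsilon .\label{smooth}
\end{gather}

Let $g$ be $h$ plus the cube field of mass $\delta N$ on $\Lambda B$, for a
new small $\delta$. Define $\rho,u,w$ by (\ref{r}) for the pair $(g,v)$, and
write $o(1)$ for terms that vanish as $d\to0$ at fixed $\delta,\Lambda$. Let
$G(\zeta)$ be the change of $\ln Z$ caused by the Hermitian source
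$\sum(\zeta_x\Phi_x^\dagger+\mbox{H.c.})$. It is convex, so (\ref{bg}) gives
$\sum g\rho\ge(1-d)|g|$ and $G(g)\ge2(1-d)|g|$. From (\ref{amp}),
$\sum g\rho^2\le(1+d)|g|$ and $G(h')\le2(1+d)|h'|$. Hence
$\sum g(\rho-1)^2\le3d|g|$, and $[(\rho-1)^2]_{B'}=o(1)$.

Now $r(z)r(-z)=\rho^2[1+2z^2w+O(z^4)]$, and (\ref{amp}) holds for both signs
of $z^2$. Choosing $|z|$ small shows that $[w]_{B'}=o(1)$. To second order,
the twist therefore leaves the mean amplitude unchanged.

Apply the convexity inequality
\begin{equation}
G(\zeta')-G(\zeta)\ge2\re\sum_x(\zeta_x'-\zeta_x)^*\,r_x(i\theta)
\end{equation}
to $\zeta=ge^{i\theta v}$ and $\zeta'=h'e^{i\theta u}$. Its right side is
\[
2|h'|-2|g|+\theta^2\sum g(v-u)^2+N[O(\theta^4)+o(1)] .
\]
Expanding its left side by (\ref{Z}) gives
\[
\sum g(v-u)^2+\E_{h'}(u)\le\E_g(v)+N[C\theta^2+o(1)/\theta^2].
\]
Since $G$ is Lipschitz in $\sum|\zeta_x|$, Eq.~(\ref{Z}) also gives
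$|\E_g(v)-\E_h(v)|\le CN(\theta^2+\delta/\theta^2)$. Choosing $\theta$,
$\delta$ and $d$ small in this order proves (\ref{transfer}). Finally
$r_{x+e}(z)-r_x(z)=O(1/\ell)$ for $|z|\le1$ by (iv), as neighboring blocks
nearly coincide. Thus $\rho_{x+e}-\rho_x$ and $\rho_{x+e}u_{x+e}-\rho_xu_x$
are $O(d)$, which gives (\ref{smooth}).

For the next step, take a cube $B$ of side $R$ and a direction $e$, and set
\[
\|\nabla_ku\|^2=|B|^{-1}\!\!\sum_{x,\,x+ke\in B}\!\!(u_{x+ke}-u_x)^2 .
\]
Call $u$ {\it $E$-cheap} if $|u|\le1$, $\|\nabla_1u\|^2\le\varepsilon$, and
$\E_{h'}(u)\le E$ for every cube field $h'$ of mass at most $\Lambda E$ on a
translate of $B$ that meets $B$.

{\it Step 2. Given $0<\gamma_0\le1/8$, there are $\Lambda$ and $\varepsilon$
such that, for small $d$, large $R$ and $E\le R^{1/2}$, every $E$-cheap $u$
has $\|\nabla_ku\|<\gamma_0$ for all $k$.}

We show that a cheap rough function produces another one that is rough on a
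shorter scale. Let $J$ be a large integer. Suppose that $u$ is $E$-cheap and
$\|\nabla_ku\|\ge\gamma\ge\gamma_0$, and put $k'=\lfloor k/J\rfloor$. The
triangle inequality gives
$\|\nabla_ku\|\le J\|\nabla_{k'}u\|+J\sqrt\varepsilon$. For small
$\varepsilon$, therefore, $\|\nabla_{k'}u\|\ge\gamma/2J$, and in particular
$k'\ge1$.

With independent standard Gaussians $\xi_y$, define
\[
\Gamma_x=K|B|^{-1/2}\sum_{y\in B-B}\xi_yu_{x+y},\qquad K=4J/\gamma,
\]
and $v=\sin\Gamma$. The background is translation invariant, so the mean of
$\E_h(v)$ is at most $8K^2E$ for any cube field $h$ on $B$ of mass at most
$\Lambda E$. For $x\in B$, the variance $V$ of $\Gamma_{x+k'e}-\Gamma_x$ is at
least $K^2\|\nabla_{k'}u\|^2\ge4$. One of the two variables has variance at
least $V/4$. Hence the mean of $(v_{x+k'e}-v_x)^2$ is at least
$\frac12-\frac32e^{-V/2}>\frac14$.

It follows that $\|\nabla_{k'}v\|^2$, which never exceeds 4, has mean at least
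$1/8$. It is thus at least $1/16$ with probability at least $1/64$. By
Markov's inequality, some realization has both $\|\nabla_{k'}v\|\ge1/4$ and
$\E_h(v)\le800K^2E$. Give $h$ the mass $E'=10^6K^2E$, which is allowed for
large $\Lambda$, and apply Step 1 with $\varepsilon\le10^{-4}$. We get an
$E'$-cheap $u'$ with $[(v-u')^2]_B\le(0.03)^2$, hence
$\|\nabla_{k'}u'\|\ge1/8$.

Now iterate with $\gamma=1/8$. Fix $J$ so large that $10^6(32J)^2\le J^{9/4}$.
Each round divides $k$ by at least $J$, so the masses stay below
\begin{equation}
C(\gamma_0)\,R^{1/2+9/4}\ll R^3 ,
\label{dim}
\end{equation}
and the fields remain weak. After at most $\log_JR$ rounds we reach $k<J$,
contradicting $k'\ge1$.

{\it Step 3. For small $d$, any fixed $N$, and all large $B$, the cube field
$h=N1_B/|B|$ satisfies}
\begin{equation}
\E_h(1)\ge N/2 .
\label{stiff}
\end{equation}

We work from large scales inward. Let $h_i$ have mass $N_i=100^iN$ on the cube
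$B_i=10^{4i}B$. If $B$ has side at least $N^2$, then $N_i$ is at most the
square root of the side of $B_i$. For large $i$ we have
$\max h_i\le\beta mM_0/10$. By (iii), the response to the twist $v=1$ is then
$u_x\le1/10$, so $\E_{h_i}(1)\ge0.9(1-d)N_i\ge N_i/2$.

Suppose that $\E_{h_{i+1}}(1)\ge N_{i+1}/2$ but $\E_{h_i}(1)<N_i/2$. Step 1,
applied to $h_i$ and $v=1$, gives a function $u$ with $[u]_{B_i}\ge0.29$ that
is $N_i$-cheap for the cube $B_{i+1}$. Use Step 2 with $\gamma_0=10^{-9}M_0$
in all three directions. It gives $[(u-\bar u)^2]_{B_{i+1}}\le9\gamma_0^2$,
where $\bar u=[u]_{B_{i+1}}$. Hence $\bar u\ge0.28$. The triangle inequality
for the form (\ref{form}) yields
\[
\E_{h_{i+1}}(u)\ge(0.28/\sqrt2-10^{-3})^2N_{i+1}>3N_i .
\]
This contradicts cheapness. Induction down to $i=0$ proves (\ref{stiff}). All
constants were fixed before $d$, independently of $N$ and $B$.

{\it The order parameter at $T_c$.} ---
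Pass to a limit of the backgrounds, first in $L$ and then in $j$. It is an
equilibrium state at $p_0$. Let $\nu$ be the distribution of
$\zeta=\langle\Delta_x\rangle/M_0$ over its pure phases, which has mean $1-d$.
Couple sources $a,b$ to $[\Phi^\dagger]_B$ and $[\Phi]_B$. As $B$ grows, the
normalized partition function tends locally uniformly to
\begin{equation}
\mathcal Z(a,b)=\int e^{a\zeta^*+b\zeta}\,d\nu(\zeta).
\end{equation}
Indeed, the equal-time moments converge by the ergodic theorem. The time
dependence drops out because a time derivative inserts a spatial average $X$
of commutators with $H$. These have zero mean in every pure phase, so
$\langle X^\dagger X\rangle\to0$. One concludes with H\"older's inequality and
the Schatten norm bound
$\|X\varrho^y\|_{1/y}\le\|X\|^{1-2y}\langle X^\dagger X\rangle^y$, valid for
the Gibbs density matrix $\varrho$ and $0<y\le1/2$.

By (i), $\mathcal Z\neq0$ when $\re a,\re b>0$. The functions
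$(2N)^{-1}\ln\mathcal Z(Ne^z,Ne^{-z})$ are thus analytic for $|\im z|<\pi/2$.
They are bounded at $z=0$ and their real parts are locally bounded above. At
$z=i\alpha$ they converge, as $N\to\infty$, to
\begin{equation}
S(\alpha)=\max_{\zeta\in\operatorname{supp}\nu}\re(e^{-i\alpha}\zeta).
\end{equation}
By Vitali's theorem the even function $S$ is analytic for $|\alpha|<\pi/2$,
and derivatives converge. The bound (\ref{stiff}), valid for every $N$, then
gives $S''(0)\le-1/2$.

Assume now that (A) fails, so that the closure $\mathcal A$ of the set of
amplitudes contains no interval. First let $\mu\ne-U/2$. The maximizing point
is $\zeta=e^{i\alpha}(S+iS')$, and $M_0|\zeta|\in\mathcal A$. The continuous
function $S^2+S'^2$ must then be constant, that is, $S'(S+S'')=0$. Since $S$
is not constant, $S=S(0)\cos\alpha$. Letting $\alpha\to\pm\pi/2$ shows that
$\nu$ lives on the real axis. But (\ref{ray}) gives
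$\int\zeta^2d\nu\le(\int\zeta\,d\nu)^2$. Thus $\nu$ is a point mass, and
$(1-d)M_0\in\mathcal A$. This holds for every small $d$, so $\mathcal A$
contains an interval after all.

At half filling, let $\omega=(n_A-n_B)/4M_0$ be the charge order of a phase.
Add a staggered potential conjugate to $\omega$, of strength $2Ny$ and with
the spatial profile of the pair sources. For small complex $y$ the Hermitian
part of the matrix in (\ref{det}) stays positive. As above,
$\max[\re(e^{-i\alpha}\zeta)+y\omega]$ is analytic at $y=0$. It is even in $y$
by translation symmetry, so all maximizers at $y=0$ have $\omega=0$. Their
amplitude is $M_0|\zeta|$, and the preceding paragraph applies unchanged. This
completes the proof of (A).

{\it The pairing transition.} ---
Statement (B) follows from a bound on energy-like susceptibilities by pair
correlations, in the spirit of Lebowitz's bounds for ferromagnets
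\cite{lebowitz}. Let $o$ be a site orbital or an orbital $(x\pm y)/\sqrt2$ on
a bond. Put $Y=1+\Delta_o$, and let $X$ be $\Delta_o^\dagger Y$ or
$Y\Delta_o^\dagger$. Thus $X=\Delta_o^\dagger+Q$, with
$Q=\Delta_o^\dagger\Delta_o$ or $\Delta_o\Delta_o^\dagger$. Treating the
factors $Y$ as sources, Eq.~(\ref{ray}) gives, for two space-time translates
in the Gibbs state of $H_m$,
\[
\langle Y_1Y_2\rangle\langle X_1X_2\rangle\le
\langle X_1Y_2\rangle\langle Y_1X_2\rangle .
\]
Since $\langle Y_1Y_2\rangle\ge1$ by (ii), it follows that
\[
\langle X_1;X_2\rangle\le C\big(|\langle X_1;\Delta_2\rangle|
+|\langle\Delta_1;X_2\rangle|+|\langle\Delta_1;\Delta_2\rangle|\big).
\]
Hence $\langle Q_1;Q_2\rangle$ is bounded above by correlations in which one
factor is a single pair operator. Each of these has a space-time $L^1$ norm at
most $C/m$. To see this, add a source $\pm mz/2$ for that operator at each
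point, with the sign of the correlation. It is admissible for $|z|<1$, so (iv)
and Cauchy's estimate apply.

The susceptibility of $\sum Q$ per site is therefore at most $C/m$. Because
$n_o-1=\Delta_o^\dagger\Delta_o-\Delta_o\Delta_o^\dagger$, the same is true
for the density, the double occupancy and the kinetic energy. Let $O$ be one
of these, and let $P_\lambda(m)$ be the pressure of $H_m-\lambda\sum_xO_x$ at
$p_0$. Then $0\le\partial_\lambda^2P_\lambda\le C/m$ for small $|\lambda|$, and
\begin{equation}
\varphi(y)=\lim_{m\downarrow0}\frac{P_{ym}(m)-P_0(0)}{m}
=\max\big[y\langle O\rangle+2|\langle\Delta\rangle|\big],
\end{equation}
where the maximum is over pure phases. The convex function $\varphi$ has
$\varphi''\le C$. Its slope thus passes through every value strictly between
the extreme equilibrium values $O_-<O_+$. At such a point a maximizing pure
phase has $\langle O\rangle=\varphi'(y)$.

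If that phase were not superconducting, we would have
$y\varphi'(y)=\varphi(y)\ge\max(yO_-,yO_+)$. This forces $y=0$ and
$M(p_0)=0$. But then $\varphi=\max(yO_-,yO_+)$ has a kink, a contradiction.
This proves (B).

{\it Discussion.} ---
At an ordinary first-order transition two phases coexist, or finitely many up
to symmetry. By (A) and (B), neither the order parameter nor the density,
double occupancy, energy or entropy of the 3D AHM can jump in that way.
Statement (A) also excludes a jump of Thouless type, with a single phase up to
symmetry. This covers quarter filling and the intermediate couplings of
Refs.~\cite{szb,zhu}, where no expansion applies. By a particle-hole
transformation \cite{shiba} it covers the N\'eel transition of the half-filled
repulsive model as well. The dimension enters only through (\ref{dim}). The
proof is unchanged for unequal hoppings along the three axes, so it applies to
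layered systems with any nonzero interlayer hopping.

Where $M=0$ there is no superconducting phase, so (B) forbids any jump of the
double occupancy. The splitting of $T^*$ from $T_c$ seen in Ref.~\cite{szb} is
therefore not accompanied by a first-order line in the normal state. This
agrees with DMFT calculations in which the pairing transition ends below $T_c$
\cite{toschi}. Our equilibrium argument says nothing about the metastable
solution itself.

We have not computed $T_c$, nor proved that it is positive at quarter filling.
Nor have we excluded the coexistence of infinitely many phases unrelated by
symmetry. We know of no indication that this happens on the cubic lattice, and
it is now the only way in which the transition could fail to be continuous.

\end{document}
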